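\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rs}{\rho_\star}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Next}{\mathsf{Next}}
\newcommand{\Ins}{\mathsf{Ins}}
\newcommand{\Offer}{\textsc{offer}}
\newcommand{\Restart}{\textsc{restart}}
\newcommand{\Stop}{\textsc{stop}}
\DeclareMathOperator{\polylog}{polylog}
\allowdisplaybreaks

\title{The Optimal Single-Pass Ratio for Monotone Submodular Maximization under a Matroid Constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

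\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ be the positive root of $e^\alpha=\alpha+2$, and let $\rs=1/(\alpha+2)=0.3178\ldots$.
Feldman, Liu, Norouzi-Fard, Svensson and Zenklusen showed that one pass over a stream of $n$ elements suffices to maximize a monotone submodular function over a matroid of rank $K$ with ratio $\rs-\eps$, using space nearly linear in $K$.
Hajiaghayi, Mittal and Monemizadeh recently ruled out the ratio $0.31857$ for space $K\polylog n$ and conjectured that $\rs$ is optimal.

We prove this conjecture, and we extend it from semi-streaming space to space nearly linear in the length of the stream.
For every $\eps>0$, a randomized single-pass algorithm with ratio $\rs+\eps$ needs $n/(\log n)^{O_\eps(1)}$ bits as soon as $K\ge(\log n)^{O_\eps(1)}$.
This holds for unweighted coverage functions and partition matroids.
In particular, no algorithm with space polynomial in $K$ and $\log n$ beats $\rs$.

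We also show that beating $\rs$ requires holding $2^{K^{\Omega_\eps(1)}}$ elements even if all other memory is free.
Hence $\rs$ is also the optimal competitive ratio of randomized online algorithms with free disposal on partition matroids.
\end{abstract}

\section{Introduction}

Let $E$ be a finite set. A function $f\colon 2^E\to\mathbb{R}_+$ is \emph{submodular} if $f(S)+f(S')\ge f(S\cup S')+f(S\cap S')$ for all $S,S'\subseteq E$, and it is \emph{monotone} if adding elements never decreases it.
The basic example is a \emph{coverage function}, where each element is a set of points and $f(S)$ counts the points in the union of the members of $S$.
Given a monotone submodular function $f$ and a matroid $(E,\mathcal I)$ of rank $K$, we consider the problem
\[
  \text{maximize } f(S)\quad\text{subject to } S\in\mathcal I .
\]
Two special cases are a \emph{cardinality constraint}, $|S|\le K$, and a \emph{partition matroid}, where $E$ is split into $K$ parts and $S$ may contain one element of each.
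In the single-pass streaming model, the $n=|E|$ elements are presented once, in an adversarial order, to an algorithm with limited memory.

For a cardinality constraint the best ratio is known. Threshold algorithms achieve $\frac12-\eps$~\cite{BMKK}. Huang, Kakimura, Mauras and Yoshida~\cite{HKMY} ruled out ratios above $2-\sqrt2$, and Feldman, Norouzi-Fard, Svensson and Zenklusen~\cite{FNSZ} then ruled out ratios above $\frac12$.

For matroids, Huang et al.~\cite{HKMY} proved that the ratio $\frac{K}{2K-1}+\eps$ requires $\Omega(n/K)$ space. They also showed that ratios approaching $\frac12$ can be attained with space $K^{O(K)}$, independently of $n$.
With space nearly linear in $K$, the best known ratio is $\rs-\eps$, due to Feldman, Liu, Norouzi-Fard, Svensson and Zenklusen~\cite{FLNSZ}, where
\[
  \rs=\frac1{\alpha+2}=0.3178\ldots,\qquad e^{\alpha}=\alpha+2,\quad \alpha=1.1461\ldots .
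\]
The first hardness result below $\frac12$ is very recent. Hajiaghayi, Mittal and Monemizadeh~\cite{HMM} proved, with a numerically optimized certificate, that $K\polylog n$ bits do not suffice for the ratio $0.31857$. They conjectured that $\rs$ is tight.
Their instances have only $K^{1+o(1)}$ elements, so they also leave open whether space $K^2$, say, allows a ratio close to $\frac12$.

\subsection{Our contributions}

We answer both questions. The ratio $\rs$ is optimal, and it remains optimal until the algorithm can store almost the whole stream. Table~\ref{tab:results} compares our results with earlier ones.

\begin{table}[t]
\centering
\caption{Single-pass results for a matroid constraint, for constant $\eps>0$.}\label{tab:results}
\begin{tabular}{llll}
\toprule
 & Ratio & Space & Reference\\
\midrule
Algorithm & $\rs-\eps$ & $\widetilde O(K)$ & \cite{FLNSZ}\\
 & approaching $\frac12$ & $K^{O(K)}$ & \cite{HKMY}\\
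\midrule
Hardness & $\frac K{2K-1}+\eps$ & $\Omega(n/K)$ & \cite{HKMY}\\
 & $0.31857$ & more than $K\polylog n$ bits & \cite{HMM}\\
 & $\rs+\eps$ & $n/\polylog n$ bits, if $K\ge\polylog n$ & Theorem~\ref{thm:main}\\
 & $\rs+\eps$ & $2^{K^{\Omega(1)}}$ elements, other memory free & Theorem~\ref{thm:held}\\
\bottomrule
\end{tabular}
\end{table}

We work in the following model, which is generous to the algorithm. As in~\cite{HMM}, the function is public, so no assumption about oracle access is needed.

\begin{definition}[Streaming model]
A \emph{catalogue} is a family of sets divided into parts, and it is known to the algorithm in advance. Each element of the stream is a copy of a set of the catalogue, or an empty set placed in some part.
An algorithm with \emph{space} $s$ keeps $s$ bits between consecutive arrivals. Computation, random bits, the values of $n$ and $K$, and the current position in the stream are free.
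The algorithm must output elements that occurred in the stream, at most one from each part. It has \emph{ratio} $\rho$ if on every stream the expected number of points covered by its output is at least $\rho$ times the optimum for that stream.
\end{definition}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $c$ such that the following holds for all sufficiently large $n$ and all $K$ with $(\log n)^c\le K\le n/2$.
Every randomized single-pass algorithm with ratio $\rs+\eps$ on streams of $n$ elements and partition matroids of rank $K$ needs space at least $n/(\log n)^c$.
This is true already for unweighted coverage functions on at most $(\log n)^c$ points.
\end{theorem}

The elements in Theorem~\ref{thm:main} have names of $O(\log n)$ bits, so the space bound is optimal up to a polylogarithmic factor. For the same reason the theorem applies to the element-store model of~\cite{HKMY} with words of $O(\log n)$ bits. For polylogarithmic and larger ranks, it lowers the ratio in their $\Omega(n/K)$ bound from $\frac K{2K-1}$ to $\rs$.
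Taking $K=\lceil(\log n)^c\rceil$ shows that an algorithm with ratio $\rs+\eps$ whose space is independent of $n$, apart from the word size, needs space $2^{K^{\Omega(1)}}$.

Our second theorem limits only the number of elements that are kept. An algorithm \emph{holds at most $s$ elements} if it maintains a set of at most $s$ elements, cannot recover an element that it has dropped, and outputs a subset of its final set. It may remember everything else about the past.

\begin{theorem}\label{thm:held}
For every $\eps>0$ there is a constant $c>0$ such that, for all sufficiently large $K$, no randomized single-pass algorithm that holds at most $2^{K^c}$ elements has ratio $\rs+\eps$ for coverage functions and partition matroids of rank $K$.
\end{theorem}

An online algorithm with free disposal holds at most $K$ elements. Theorem~\ref{thm:held} therefore shows that the randomized $\rs$-competitive algorithm of Chan, Huang, Jiang, Kang and Tang~\cite{CHJKT} for partition matroids is optimal.

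Some lower bound on $K$ is necessary in Theorem~\ref{thm:main}, because the algorithm of~\cite{HKMY} has space $n^{o(1)}$ when $K=o(\log n/\log\log n)$.
Our exponents depend on $\eps$, and we do not determine whether $2^{K^{\Omega(1)}}$ can be replaced by $2^{\Omega(K)}$.

\subsection{Our techniques}

\paragraph{What we borrow.}
As in~\cite{HKMY}, a few valuable \emph{red} elements are hidden among many \emph{blue} ones.
The architecture of the instance is that of Hajiaghayi, Mittal and Monemizadeh~\cite{HMM}, and it is related to the random-walk blueprints of Assadi, Jiang and Xiang~\cite{AJX1,AJX2}.
Each part follows a random walk and makes a \emph{sale} whenever the walk reaches a new record. Each point follows a walk too, and makes \emph{offers} on certain dates.
The optimum pairs the last sales of the parts with designated offers of the points, which for us are the last offers.
The walks are determined by keys that are revealed gradually, and every element carries a guess of the future keys.
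An element with a wrong guess covers points whose future walk copies that of its own part.
One bounds the value of such elements by giving a price to each point and a charge to each part.
We also use the random delays of~\cite{AJX2} to synchronize parts and points.
Our proofs are self-contained, and they add two ingredients.

\paragraph{An exact rule for offers.}
In~\cite{HMM}, the behavior of a point and its price are given by tables that are optimized numerically. We give an explicit rule under which a point starts afresh at each offer.
Suppose that the walk rises at most $M$ levels above an offer. The rule makes the expected price of the point proportional to $\gamma^{M}$, where $\gamma$ is the growth factor of the sales, for \emph{every} path with $M$ below a fixed bound.
The algorithm is then indifferent among the last few sales of a part, and the resulting bound tends to exactly $\rs$.
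The rule comes from a pathwise identity for a randomized stopping time (Lemma~\ref{lem:embed}).

\paragraph{Exponentially many keys.}
The space bound is governed by the number of possible keys, which we make exponential in a power of the number of parts.
A part is described by a constant number of symbols from an alphabet of size $O(\ell)$, so there are $\ell^{O(1)}$ parts. A key is a word of length $\ell$ that selects a small fraction of the alphabet.
An element covers points whose descriptions arise from that of its part by inserting symbols selected by the guessed keys.
The guessed key sees the inserted symbol, while an unrelated key almost always ignores it.
There are $2^{\Omega(\ell)}$ pairwise unrelated keys, so we can take $\ell=O(\log n)$.

\subsection{Related work}

Offline, the optimal ratio with polynomially many value queries is $1-1/e$~\cite{CCPV,NW}.
The first single-pass algorithms for matroids achieved $\frac14$~\cite{CK,CGQ}.
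The constant $\rs$ first appeared in~\cite{CHJKT}, where it was also shown to be optimal for a restricted class of deterministic online algorithms.
Better ratios are possible with several passes~\cite{FLNSZ,HMM} or in random order~\cite{BFLS}.
Hiding the important edges of a graph until later arrivals reveal them is the basis of the streaming lower bounds for matching~\cite{GKK,Kap,AJX1,AJX2}; see~\cite{HMY} for submodular matching.
Coverage functions built from random sets were used in~\cite{FNSZ} to prove the bound $\frac12$ for a cardinality constraint.

\subsection{Organization}

Section~\ref{sec:lower} states the properties of the hard function and derives Theorems~\ref{thm:main} and~\ref{thm:held} from them.
Section~\ref{sec:schedule} constructs the random process that produces the constant $\rs$.
Section~\ref{sec:function} turns this process into the hard function.

\section{Lower Bounds for Matroid Constraints}\label{sec:lower}

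We write $[k]=\{1,\dots,k\}$. Fix $\eta\in(0,1)$ and positive integers $B\ge 2/\eta$, $H$ and $\ell$.
A \emph{key} is a word in $[B]^\ell$. Two keys are \emph{far} if they agree in at most $\eta\ell$ positions; in particular, far keys are distinct. By Hoeffding's inequality,
\begin{equation}\label{eq:far}
  \Pr[\text{a uniformly random key is not far from a given key}]\le e^{-\eta^2\ell/2}.
\end{equation}
A \emph{label} is a sequence $\sigma=(\sigma_1,\dots,\sigma_H)$ of keys.
Each set of our catalogue has a label $\sigma$ and a \emph{phase} $h\in[H]$. Relative to a label $\kappa$, the set is
\begin{itemize}
\itemsep=0pt
\item \emph{red} if $\sigma=\kappa$;
\item \emph{blue} if $\sigma_i=\kappa_i$ for all $i<h$, and $\sigma_i$ is far from $\kappa_i$ for all $i\ge h$.
\end{itemize}

\begin{lemma}\label{lem:hard}
For every $\eps\in(0,1)$ there are constants $\eta,B,H$ as above and a positive integer $c_0$ such that the following holds for every $\ell$.
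There is a catalogue with $K_0=\Theta(\ell^{c_0})$ parts, on $O(\ell K_0)$ points, in which every part has at most one set with any given label.
Let $f(S)$ be the fraction of the points covered by $S$. Then for every label $\kappa$:
\begin{enumerate}
\itemsep=0pt
\item[(i)] [Optimal value] The red sets together have value at least $1-\eps$.
\item[(ii)] [Output value] Every independent family of blue sets has value at most $\rs+\eps$.
\end{enumerate}
\end{lemma}

Lemma~\ref{lem:hard} is proved in Sections~\ref{sec:schedule} and~\ref{sec:function}. Note that the red sets form an independent family. We first use the lemma to prove both theorems, with $4\eps$ in place of $\eps$ and with $\eps<1/8$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:hard} with $\ell=\lceil 4\eta^{-2}\ln n\rceil$, so that the bound in~\eqref{eq:far} is at most $n^{-2}$.
Put $c=c_0+2$ and $N=\lfloor n/(2HK_0)\rfloor$. For large $n$, both $K_0$ and the number of points are at most $(\log n)^c$.

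The \emph{batch} for phase $h$ and label $\sigma$ consists of $K_0$ elements, one from each part. It contains the set with label $\sigma$ if the part has such a set and its phase is $h$, and it contains an empty set otherwise.
Draw a uniformly random label $\kappa$. We define two kinds of phases.
\begin{itemize}
\itemsep=0pt
\item In a \emph{null} phase $h$, we draw independent uniform sequences $Z_1,\dots,Z_N$ of $H-h+1$ keys each, and we present the batches for phase $h$ and the labels $(\kappa_1,\dots,\kappa_{h-1},Z_i)$, for $i=1,\dots,N$.
\item A \emph{planted} phase is the same, except that one of the $N$ labels, chosen uniformly, is replaced by $\kappa$.
\end{itemize}
For $0\le h\le H$, let $\mathcal D_h$ be the distribution of the stream in which phases $1,\dots,h$ are null and phases $h+1,\dots,H$ are planted.
The stream ends with $n-HNK_0\ge K$ empty sets, spread over the $K_0$ parts and $K-K_0$ new ones so that every part is nonempty. Thus it has length $n$ and rank $K$.

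Consider an algorithm with space $s$ and ratio $\rs+4\eps$, and let $a_h$ be the expected value of its output under $\mathcal D_h$.
A stream from $\mathcal D_0$ contains all red sets, so
\[
a_0\ge(\rs+4\eps)(1-\eps)\ge\rs+3\eps.
\]
In a stream from $\mathcal D_H$, all sets from the catalogue are blue, except with probability $HN\cdot H n^{-2}\le H/n$. Hence $a_H\le\rs+\eps+H/n$, and $a_0-a_H\ge\eps$ for large $n$.

We claim that $|a_{h-1}-a_h|\le\sqrt{s/N}$ for every $h\in[H]$. To prove this we may fix the random bits of the algorithm.
Let $U$ consist of $\kappa_1,\dots,\kappa_{h-1}$ and the memory state before phase $h$. Under both $\mathcal D_{h-1}$ and $\mathcal D_h$ the earlier phases are null, so $U$ is independent of $\kappa_{\ge h}=(\kappa_h,\dots,\kappa_H)$.
We can therefore generate both distributions as follows. Draw $U$, run a null phase $h$ with $Z_1,\dots,Z_N$, and let $V$ be the resulting memory state. For $\mathcal D_{h-1}$, set $\kappa_{\ge h}=Z_I$ with a uniform index $I\in[N]$. For $\mathcal D_h$, draw $\kappa_{\ge h}$ independently of everything else.
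In both cases the rest of the run is the same randomized function of $(U,V,\kappa_{\ge h})$.

The variables $U,Z_1,\dots,Z_N$ are independent and $V$ has $s$ bits. So the mutual informations, measured in nats, satisfy
\[
  \sum_{i=1}^N \mathrm I(Z_i;U,V)=\sum_{i=1}^N \mathrm I(Z_i;V\mid U)\le \mathrm I(Z_1,\dots,Z_N;V\mid U)\le s\ln2 .
\]
By Pinsker's inequality and concavity, the total variation distance between the two laws of $(U,V,\kappa_{\ge h})$ is at most
\[
  \frac1N\sum_{i=1}^N\sqrt{\mathrm I(Z_i;U,V)/2}\le\sqrt{s/N}.
\]
The claim follows, since $f$ takes values in $[0,1]$.

Summing over $h$ gives $\eps\le H\sqrt{s/N}$. Thus $s\ge\eps^2N/H^2=\Omega(n/(\log n)^{c_0})$, which exceeds $n/(\log n)^c$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:held}]
Apply Lemma~\ref{lem:hard} with the largest $\ell$ for which $K_0\le K$, so that $\ell=\Omega(K^{1/c_0})$. Put $c=1/(2c_0)$.
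Draw a uniformly random label $\kappa$. In phase $h$, present the batches for phase $h$ and \emph{all} labels that begin with $\kappa_1,\dots,\kappa_{h-1}$. Finish with $K$ empty sets, one in each of $K$ parts.
This stream contains all red sets, so its optimum is at least $1-\eps$.

The sets of phase $h$ that the algorithm holds at the end of that phase are independent of $\kappa_h,\dots,\kappa_H$.
By~\eqref{eq:far}, each of them fails to be blue with probability at most $He^{-\eta^2\ell/2}$.
Every set in the output was held at the end of its own phase. Hence the output contains a set of the catalogue that is not blue with probability at most $2^{K^c}H^2e^{-\eta^2\ell/2}=o(1)$.
Its expected value is therefore at most $\rs+\eps+o(1)$, which is less than $(\rs+4\eps)(1-\eps)$ for large $K$.
\end{proof}

\section{A Random Schedule of Sales and Offers}\label{sec:schedule}

This section involves no algorithms, and all its parameters depend only on $\eps$.
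Let $C,T,\Delta,L$ be positive integers. We call the numbers $1,\dots,T$ \emph{dates}.
\begin{itemize}
\itemsep=0pt
\item A \emph{part record} $A$ consists of a \emph{delay} $d\in[\Delta]$ and a \emph{digit} in $\bbZ_C$ for each date.
\item A \emph{point record} $F$ consists of a delay $d\in[\Delta]$ and, for each date, a digit in $\bbZ_C$ and a \emph{seed} in $[0,1)$.
\end{itemize}
Unless we say otherwise, all entries of a random record are independent and uniform.

A point record will have a date $\tau'(F)$. Given a part record $A$ and a date $t$ with $\Pr[\tau'=t]>0$ and $t+L-1\le T$, the \emph{spliced record} $F^{A,t}$ is the following random point record.
Its delay and its entries at dates before $t$ are taken from a random point record conditioned on $\tau'=t$.
Its digits at the dates $t,\dots,t+L-1$ are copied from $A$. All its other entries are fresh and uniform.

For $q\in[0,1]$, let $\Phi(q)=1-q+q\ln q$, with $\Phi(0)=1$. Taking tangents to the concave function $1-e^{-x}$ gives
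\begin{equation}\label{eq:tangent}
  1-e^{-x}\le\Phi(q)+qx\qquad(x\ge0,\ q\in[0,1]).
\end{equation}

\begin{lemma}\label{lem:schedule}
For every $\eps\in(0,1)$ there are $C,T,\Delta,L$, a set $\cT\subseteq[T-L]$ of \emph{open} dates, and measurable functions
\[
  \tau(A),\ \tau'(F)\in\cT\cup\{\infty\},\qquad v_t(A)\ge0\ \ (t\in\cT),\qquad \lambda(A)\ge0,\qquad q(F)\in[0,1],
\]
where $v_t(A)$ depends only on the delay and on the digits before date $t$, with the following properties.
\begin{enumerate}
\itemsep=0pt
\item[(i)] [Balance] $\E[v_t\cdot\one\{\tau=t\}]=\Pr[\tau'=t]>0$ for all $t\in\cT$, and $\Pr[\tau'<\infty]\ge1-\eps$.
\item[(ii)] [Charge] $v_t(A)\cdot\E[q(F^{A,t})]\le\lambda(A)$ for every part record $A$ and every $t\in\cT$.
\item[(iii)] [Total cost] $\E[\Phi(q)]+\E[\lambda]\le\rs+\eps$.
\end{enumerate}
\end{lemma}

Here $v_t$ is the size of a part's sale at date $t$, while $\tau$ and $\tau'$ are the dates of the last sale and the last offer. We call $q$ the \emph{price} of a point and $\lambda$ the \emph{charge} of a part.
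We first describe the life of a point without reference to dates, and we assign dates in Section~\ref{sec:calendar}.

\subsection{Construction of the Life of a Point}\label{sec:life}

Fix a positive integer $m$, and put
\[
  \gamma=1+\frac1m,\qquad C=2m+1,\qquad a=\lceil\alpha m\rceil .
\]
The \emph{walk} starts at $0$ and takes independent steps, $+1$ with probability $m/C$ and $-1$ with probability $(m+1)/C$.
A \emph{path} is a sequence $\omega$ that starts at $0$, has steps $\pm1$, and tends to $-\infty$. We write $M(\omega)$ for its maximum.
The walk is almost surely a path. By the gambler's ruin formula, its maximum $M$ satisfies
\begin{equation}\label{eq:ruin}
  \Pr[M\ge x]=\gamma^{-x},\qquad \Pr[M=x]=\frac{\gamma^{-x}}{m+1}\qquad(x=0,1,2,\dots).
\end{equation}
Define
\[
  \varphi(x)=\max\{0,\,1-\gamma^{x-a}\},\qquad r=\E[\varphi(M)],\qquad \theta=\E\bigl[\gamma^{M-a}\one\{M<a\}\bigr].
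\]
The function $\varphi$ is non-increasing and $r>0$. By~\eqref{eq:ruin},
\begin{equation}\label{eq:rtheta}
  \theta=\frac{a\gamma^{-a}}{m+1},\qquad r=1-\gamma^{-a}-\theta .
\end{equation}

The procedure $\Next(b)$ takes an integer $b\ge1$ and watches a path. Heights are measured from the level at which it is called. Its outcome is \Offer, \Restart{} or \Stop.

\begin{definition}[The procedure $\Next(b)$]\label{def:next}\leavevmode
\begin{enumerate}
\itemsep=0pt
\item If $\varphi(b)\le r$, watch the entire remaining path, and let $M$ be its maximum height. Return \Restart{} with probability $\varphi(\max\{b,M\})/r$, and return \Stop{} otherwise.
\item If $\varphi(b)>r$, draw a threshold $z\in\{0,\dots,b\}$ with
\[
  \Pr[z\le x]=\frac{\varphi(b)-r}{\varphi(x)-r}\qquad(0\le x\le b).
\]
\begin{enumerate}
\itemsep=0pt
\item If $z=0$, return \Offer{} at once.
\item If $z\ge1$ and the path never reaches height $z$, return \Restart.
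\item Otherwise, wait until the path has reached height $z$ and has then returned to height $0$. Call $\Next(b')$, where $b'$ is the largest height seen during this wait.
\end{enumerate}
\end{enumerate}
\end{definition}

The formula in Step~2 is a distribution function, since it is positive and non-decreasing and equals $1$ at $x=b$.
The procedure terminates because a path visits height $0$ only finitely often.

The \emph{life} of a point is a sequence of \emph{epochs}, each with its own independent walk. Every epoch begins with an offer at time $0$.
After each offer, the point waits until the walk is one level below the level of that offer. It then calls $\Next(b)$, where $b\ge1$ is the largest height since the offer, measured from the new level.
The outcome \Offer{} is the next offer of the same epoch, \Restart{} begins the next epoch, and \Stop{} ends the life.

Formally, an epoch is driven by independent steps and uniform \emph{coins} in $[0,1)$, one of each for every time $i\ge1$. A call that starts at time $i$ uses the $i$-th coin; in Step~1 it returns \Restart{} when the coin is strictly below the stated probability.
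Different calls start at different times, and offers are made at stopping times. Hence, given the history up to an offer, the life from that offer on has the same law as a whole life.

An offer is \emph{kept} if the walk of its epoch subsequently stays less than $a$ levels above the level of the offer. The \emph{price} of the point is
\[
  q=\gamma^{-(\text{number of kept offers})} .
\]

\subsection{Ideas behind the Construction and a Concrete Example}

The algorithms of~\cite{CHJKT,FLNSZ} spread the capacity of a part over its recent elements, whose values span a factor of about $e^\alpha\approx\gamma^a$.
In our setting these elements are the last $a$ sales, and they correspond to kept offers. The price $q$ plays the role of the probability that this strategy leaves the point uncovered.
For the strategy to be optimal, all of the last $a$ sales must be equally attractive. A sale made $M$ levels below the final record is smaller than the last sale by a factor $\gamma^M$. So the points that it covers should have expected price proportional to $\gamma^{M}$, and we aim at $\gamma^{M-a}=1-\varphi(M)$.

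If the first offer is kept, the rest of the life must then have expected price $1-\varphi(M+1)$.
Making the second offer as soon as the walk drops by one level does not achieve this, because that offer would not account for the height $b$ that the walk has already reached.
The procedure $\Next$ corrects the difference by mixing an immediate offer with postponed offers and with restarts.

As an example, take $m=1$. Then $\gamma=2$, $a=2$, $\varphi(0)=\frac34$ and $\varphi(1)=r=\frac12$, so only Step~1 is used.
Each epoch has one offer, and the point restarts exactly when $M=0$.
The expected price is $\frac14$, $\frac12$ or $1$ according as $M=0$, $M=1$ or $M\ge2$, as desired.
The quantity in Lemma~\ref{lem:price}(b) below equals $(2-\ln2)/3\approx0.436$, which is already below $\frac12$.

\subsection{Correctness of the Prices}

Define the \emph{payoff} of a call to $\Next$ as follows. It is $0$ for \Stop{} and $r$ for \Restart. For \Offer{} it is $\varphi(M')$, where $M'$ is the maximum height from the time of the offer on.

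\begin{lemma}\label{lem:embed}
Run $\Next(b)$ on a fixed path $\omega$.
\begin{enumerate}
\itemsep=0pt
\item[(a)] The expected payoff is $\varphi(\max\{b,M(\omega)\})$.
\item[(b)] If the outcome is \Offer, then $b<a$ and the path stays below height $a$ until the offer. If the outcome is \Restart, then $b<a$ and $M(\omega)<a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number of visits of $\omega$ to height $0$. Write $M=M(\omega)$.

(a) The statement is immediate in Step~1. In Step~2, condition on $z$.
If $z=0$, the payoff is $\varphi(M)$.
If $1\le z\le M$, the recursive call runs on a suffix $\omega'$ with fewer visits to $0$, and its expected payoff is $\varphi(\max\{b',M(\omega')\})=\varphi(M)$.
If $z>M$, the payoff is $r$. Thus the expected payoff is
\[
  r+\Pr[z\le M]\cdot(\varphi(M)-r).
\]
This equals $\varphi(M)$ if $M\ge b$, and it equals $\varphi(b)$ if $M<b$.

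(b) In Step~1, a restart requires $\varphi(\max\{b,M\})>0$, that is, $\max\{b,M\}<a$.
In Step~2 we have $\varphi(b)>0$, so $b<a$. This settles case~2(a), and also case~2(b), where $M<z\le b$.
In case~2(c), the induction hypothesis gives $b'<a$, which bounds the path up to the recursive call, and it also gives the required bound after that call.
\end{proof}

\begin{lemma}\label{lem:price}
The life of a point has the following properties.
\begin{enumerate}
\item[(a)] Fix the history up to the $k$-th offer, and fix the rest of the path of that epoch to be $\omega$, with heights measured from the offer. Over the remaining coins and epochs,
\[
  \E[q]\le\gamma^{1-k}\cdot\gamma^{M(\omega)-a},
\]
with equality if $M(\omega)<a$.
\item[(b)] The total number $Y$ of offers is finite almost surely. With $\bar y=\E[\gamma^{1-Y}]$, we have
\[
  \lim_{m\to\infty}\bigl(\E[\Phi(q)]+\bar y\,\gamma^{-a}\bigr)=\rs .
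\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consecutive offers of an epoch are exactly one level apart. By Lemma~\ref{lem:embed}(b), the walk between them stays less than $a$ levels above either of them.
So if offer $k-i$, with $i\ge1$, lies in the same epoch as offer $k$, then it is kept exactly when $M(\omega)<a+i$.
By Lemma~\ref{lem:embed}(b) again, an offer that is followed by a restart is kept, and hence so are all offers of its epoch. We conclude that
\begin{equation}\label{eq:prefix}
  \text{at most $\max\{0,M(\omega)-a\}$ of the first $k-1$ offers are not kept.}
\end{equation}
In particular, if an offer is kept, then so are all earlier offers.
If $M(\omega)\ge a$, then~\eqref{eq:prefix} gives $q\le\gamma^{1-k+M(\omega)-a}$, as required.

If $M(\omega)<a$, then the first $k-1$ offers are kept, and $\E[q]=\gamma^{1-k}u(\omega)$. Here $u(\omega)$ is the expected price of a life whose first epoch has path $\omega$.
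It remains to show that $u(\omega)=1-\varphi(M(\omega))$ for all $\omega$. Let
\[
  \Gamma=\sup_\omega\bigl|u(\omega)-1+\varphi(M(\omega))\bigr|\le1 .
\]
If $M(\omega)\ge a$, no offer is kept, and $u(\omega)=1=1-\varphi(M(\omega))$.
If $M(\omega)<a$, then $q=q'/\gamma$, where $q'$ is the price computed from the offers after the first.
Condition on the run of $\Next$ that follows the first offer. The expectation of $q'$ is then $1$ for \Stop, the average of $u$ over the walk for \Restart, and $u$ of the remaining path for \Offer.
In each case it is within $\Gamma$ of one minus the payoff.
The call starts one level below the first offer, so the expected payoff is $\varphi(M(\omega)+1)$ by Lemma~\ref{lem:embed}(a).
Therefore $u(\omega)$ is within $\Gamma/\gamma$ of
\[
  \gamma^{-1}\bigl(1-\varphi(M(\omega)+1)\bigr)=\gamma^{M(\omega)-a}=1-\varphi(M(\omega)).
\]
This shows that $\Gamma\le\Gamma/\gamma$, so $\Gamma=0$.

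(b) Let $\delta$ be the probability that an offer is the last one. We compute the expected payoff of the call after an offer in two ways, now averaging over the walk too.
By Lemma~\ref{lem:embed}(a) it is $\E[\varphi(M+1)]$.
By the strong Markov property, \Offer{} has average payoff $r$, as does \Restart, so it is also $(1-\delta)r$. Hence
\[
  \delta r=\E[\varphi(M)-\varphi(M+1)]=(\gamma-1)\,\E\bigl[\gamma^{M-a}\one\{M<a\}\bigr]=\theta/m .
\]
In particular $\delta>0$. So $Y$ is geometric, and $\bar y=\delta\sum_{k\ge1}(1-\delta)^{k-1}\gamma^{1-k}$.

We have $\E[q]=1-r$, because $u=1-\varphi(M)$. The equality case of (a) gives
\begin{align*}
  \E[-q\ln q]&=\ln\gamma\sum_{k\ge1}\E\bigl[q\cdot\one\{\text{the $k$-th offer is made and kept}\}\bigr]\\
  &=\ln\gamma\sum_{k\ge1}(1-\delta)^{k-1}\gamma^{1-k}\,\theta
  =\frac{\bar y\,\theta\ln\gamma}{\delta}=\bar y\,r\,m\ln\gamma .
\end{align*}
Consequently,
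\[
  \E[\Phi(q)]+\bar y\,\gamma^{-a}=r+\bar y\,\bigl(\gamma^{-a}-r\,m\ln\gamma\bigr).
\]
As $m\to\infty$, we have $m\ln\gamma\to1$ and $\gamma^{-a}\to e^{-\alpha}=\rs$. By~\eqref{eq:rtheta}, $r\to1-(1+\alpha)\rs=\rs$. Since $0\le\bar y\le1$, the claim follows.
\end{proof}

\subsection{Assigning Dates}\label{sec:calendar}

\begin{proof}[Proof of Lemma~\ref{lem:schedule}]
Choose $m$ with $\E[\Phi(q)]+\bar y\gamma^{-a}\le\rs+\eps/2$, and choose an integer $J\ge12(m+1)/\eps$. The integers $G$, $L$ and $\Delta$ are chosen below. Put
\[
  T=\Delta+2LG,\qquad\cT=\{2LG+1,\dots,\Delta\}.
\]
We read $m$ of the $C$ digits as the step $+1$ and the others as the step $-1$. We regard each seed as encoding countably many independent uniform numbers.

\emph{Points.} A point record with delay $d$ determines a life as follows.
For $g\in[G]$, put $d_g=d+2L(g-1)$. For $i\in[2L]$, the $i$-th step and the $i$-th coin of epoch $g$ are read from the digit and the seed of date $d_g+i-1$.
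All later steps and coins of this epoch are read from the seed of date $d_g+2L-1$.
The epochs after the $G$-th are read from the seed of date $d_G+2L-1$.
A random record thus produces a life with exactly the law of Section~\ref{sec:life}, independently of $d$. Let $q(F)$ be its price. (On the null set where some walk is not a path, put $q=0$ and $\tau'=\infty$.)

An offer made at time $i<L$ of an epoch $g\le G$ is \emph{dated}, and its date is $d_g+i$. The history up to an offer with date $t$ is determined by the delay and the entries before date $t$.
Let $\tau'(F)$ be the date of the last offer, if this offer is dated and its date is open, and let $\tau'(F)=\infty$ otherwise. Let $p$ be the probability that the last offer is dated.

\emph{Parts.} A part record with delay $d$ determines a walk $W_0=0,W_1,\dots,W_{2L}$, whose $i$-th step is read from the digit of date $d+i-1$.
For $0\le i\le L$, the part makes a \emph{sale} at date $d+i$ if $W_i<J$ and $W_i$ exceeds all earlier values of the walk. Let
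\[
  M_L=\max_{0\le i\le L}W_i,\qquad\beta=\E\bigl[\gamma^{M_L}\one\{M_L<J\}\bigr],\qquad w=p/\beta .
\]
Set $v_t(A)=w\gamma^{W_{t-d}}$ if there is a sale at date $t$, and set $v_t(A)=0$ otherwise.
Let $\tau(A)$ be the date of the last sale, if $M_L<J$ and this date is open, and let $\tau(A)=\infty$ otherwise.
Call $A$ \emph{regular} if $M_L<J$ and $W_i\le-J$ for all $L\le i\le2L$. Define
\[
  \lambda(A)=\begin{cases}(\bar y/p)\,w\,\gamma^{M_L-a}+w&\text{if $A$ is regular},\\ w\,\gamma^J&\text{otherwise.}\end{cases}
\]

\emph{Parameters.} As $G,L\to\infty$, we have $p\to1$ because $Y$ is finite. By~\eqref{eq:ruin}, also $\beta\to J/(m+1)$ and $\Pr[A\text{ is not regular}]\to\gamma^{-J}$. Choose $G$ and $L$ so that
\[
  p\ge1-\frac\eps2,\qquad\beta\ge\frac{J}{2(m+1)},\qquad\Pr[A\text{ is not regular}]\le2\gamma^{-J}.
\]
Then $w\le\eps/6$. Finally, choose $\Delta\ge4LG/\eps$.

\emph{Property (i).} The date of a sale or of a dated offer is the delay plus an offset in $\{0,\dots,2LG\}$. For each such offset and each open date $t$, exactly one delay in $[\Delta]$ gives the date $t$. Hence
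\[
  \E[v_t\cdot\one\{\tau=t\}]=\frac{w\beta}\Delta=\frac p\Delta=\Pr[\tau'=t],
  \qquad \Pr[\tau'<\infty]=p\Bigl(1-\frac{2LG}\Delta\Bigr)\ge1-\eps .
\]

\emph{Property (ii).} We always have $v_t\le w\gamma^J$ and $q\le1$. So we may assume that $A$ is regular and makes a sale at date $t=d+i$.
The spliced record $F^{A,t}$ makes an offer at date $t$. Let it be the $k$-th offer. Then $k$ has the law of $Y$ given $\tau'=t$, which is the law of $Y$ given that the last offer is dated. Thus $\E[\gamma^{1-k}]\le\bar y/p$.

The offer is made at a time less than $L$, so the dates $t,\dots,t+L-1$ all belong to its epoch.
The rest $\omega$ of the path of that epoch therefore follows $W_i,\dots,W_{i+L}$ for $L$ steps and continues as a fresh walk. The remaining coins and epochs are fresh too.
By regularity, the first $L$ steps stay at height at most $M_L-W_i$ and end at height at most $-J$.
By~\eqref{eq:ruin}, we get $M(\omega)\le M_L-W_i$ except with probability $\gamma^{-J}$. Lemma~\ref{lem:price}(a) now gives
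\[
  v_t(A)\cdot\E[q(F^{A,t})]\le w\gamma^{W_i}\Bigl(\frac{\bar y}p\,\gamma^{M_L-W_i-a}+\gamma^{-J}\Bigr)\le\lambda(A).
\]

\emph{Property (iii).} We have
\[
  \E[\lambda]\le\frac{\bar y}p\,w\beta\gamma^{-a}+w+w\gamma^J\cdot2\gamma^{-J}=\bar y\gamma^{-a}+3w\le\bar y\gamma^{-a}+\frac\eps2 .
\]
Together with the choice of $m$, this proves (iii).
\end{proof}

\section{Construction of the Hard Function}\label{sec:function}

We now prove Lemma~\ref{lem:hard}, with $6\eps$ in place of $\eps$. Take the schedule given by Lemma~\ref{lem:schedule}, and let $v_{\max}=\max_{t,A}v_t(A)$. Choose the following constants, in this order.
\begin{itemize}
\itemsep=0pt
\item An integer $R\ge2$ with $R/(R-1)\le1+\eps$. Put $H=TR$.
\item A number $\eta\in(0,1)$ with $\bigl(\frac{1-\eta}{1+\eta}\bigr)^T\ge1-\eps$ and $(1+v_{\max})T\eta\le\eps$. Put $B=\lceil2/\eta\rceil$.
\item An integer $D\ge1$ such that a binomial variable with $D+1$ trials and success probability $1/(BC)$ is within a factor $1\pm\eta$ of its mean with probability at least $1-\eta/C$.
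\end{itemize}
None of these constants depends on the key length $\ell$.

\subsection{Keys and Tags}

A \emph{symbol} is a triple in $\Sigma=[\ell]\times[B]\times\bbZ_C$. A key $k\in[B]^\ell$ \emph{reads} the symbol $(i,b,c)$ as $c$ if $k(i)=b$, and as $0$ otherwise.
A \emph{tag of length $D$} is a member of $\cX_D=\bbZ_C\times\Sigma^D$. The \emph{digit} of a tag $x=(x_0;x_1,\dots,x_D)$ under $k$ is
\[
  \chi_k(x)=x_0+\sum_{j=1}^D(\text{the reading of $x_j$ by $k$})\in\bbZ_C .
\]
The same definitions apply to length $D+1$. Because of the term $x_0$, a uniform tag has a uniform digit under every key.

For $x\in\cX_D$ and $c'\in\bbZ_C$, define a random tag $\Ins(x,k,c')\in\cX_{D+1}$ as follows. Choose $i\in[\ell]$ uniformly, and insert the symbol
\[
  \bigl(i,\ k(i),\ c'-\chi_k(x)\bigr)
\]
into $x$ at one of the $D+1$ possible places, also chosen uniformly.

Call $x'\in\cX_{D+1}$ \emph{$k$-typical} if, for every $c\in\bbZ_C$, the number of its symbols of the form $(i,k(i),c)$ is within a factor $1\pm\eta$ of $(D+1)/(BC)$.
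By the choice of $D$, a uniform tag is $k$-typical with probability at least $1-\eta$.

\begin{lemma}\label{lem:insert}
Let $k$ be a key and let $c,c'\in\bbZ_C$.
\begin{enumerate}
\itemsep=0pt
\item[(a)] For every $x$, the tag $\Ins(x,k,c')$ has digit $c'$ under $k$. If $k'$ is far from $k$, then this tag has digit $\chi_{k'}(x)$ under $k'$ with probability at least $1-\eta$.
\item[(b)] Let $x$ be uniform subject to $\chi_k(x)=c$. Consider the density of $\Ins(x,k,c')$ with respect to the uniform distribution on $\{x'\in\cX_{D+1}:\chi_k(x')=c'\}$. At every $k$-typical tag of this set, the density lies in $[1-\eta,1+\eta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The key $k$ reads the new symbol as $c'-\chi_k(x)$. The key $k'$ reads it as $0$ unless $k'(i)=k(i)$, which has probability at most $\eta$.

(b) There are $|\Sigma|^D$ tags of length $D$ with digit $c$, and $|\Sigma|^{D+1}$ tags of length $D+1$ with digit $c'$.
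Suppose that $x'$ has digit $c'$ and contains $n'$ symbols of the form $(i,k(i),c'-c)$. Deleting any one of them leaves a tag with digit $c$.
So $x'$ is produced with probability $n'/\bigl((D+1)\,\ell\,|\Sigma|^D\bigr)$, and its density is $n'BC/(D+1)$.
\end{proof}

\subsection{Parts, Points and Sets}

For a label $\sigma$ and a date $t$, write $\sigma^t=\sigma_{tR}$. This key determines the digits of date $t$.

\paragraph{Parts.}
The set of parts is $\cJ=[R]\times[\Delta]\times\cX_D^T$. Thus a part $j$ has a \emph{group} in $[R]$, a delay, and a tag $x_t$ for each date. The number of parts is $K_0=|\cJ|=\Theta(\ell^{DT})$.
Under a label $\sigma$, the part has the record $A_\sigma(j)$, which consists of its delay and the digits $\chi_{\sigma^t}(x_t)$.
For fixed $\sigma$, a uniform part of any given group has a uniform record.

\paragraph{Sites.}
A \emph{site} $u$ consists of a delay, a tag $x'_t\in\cX_{D+1}$ for each date, and a seed $\xi_{t,k}\in[0,1)$ for each date $t$ and each key $k$. Let $\nu$ be the uniform probability measure on sites.
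Under a label $\sigma$, the site has the point record $F_\sigma(u)$, which consists of its delay, the digits $\chi_{\sigma^t}(x'_t)$, and the seeds $\xi_{t,\sigma^t}$. For fixed $\sigma$, this record is uniform under $\nu$.
A site is \emph{$\sigma$-typical} if $x'_t$ is $\sigma^t$-typical for every $t$. The $\sigma$-typical sites have measure at least $1-T\eta$.

\paragraph{Sets.}
The catalogue has one set $(j,\sigma)$ for each part $j$ and each label $\sigma$ such that $t=\tau(A_\sigma(j))$ is finite.
This set lies in part $j$ and has label $\sigma$. We call $t$ its date. Its phase is $(t-1)R+g$, where $g$ is the group of $j$.
To say what it covers, we first define a distribution $\mu_{j,\sigma}$ on sites.
\begin{enumerate}
\itemsep=0pt
\item Draw a point record $F$ conditioned on $\tau'(F)=t$, and give the site the delay of $F$.
\item For each date $t'$, let $y_{t'}$ be the tag $x_{t'}$ of $j$ if $t\le t'<t+L$, and a fresh uniform tag in $\cX_D$ otherwise. Put $x'_{t'}=\Ins(y_{t'},\sigma^{t'},c_{t'})$, where $c_{t'}$ is the digit of $F$ at date $t'$. The insertions are independent.
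\item For each date $t'$, let $\xi_{t',\sigma^{t'}}$ be the seed of $F$ at date $t'$. All other seeds are fresh and uniform.
\end{enumerate}
The resulting site $u$ satisfies $F_\sigma(u)=F$. Let $\psi_{j,\sigma}$ be the density, with respect to $\nu$, of the measure
\[
  \frac{v_t(A_\sigma(j))}{K_0}\,\mu_{j,\sigma}.
\]
It vanishes at sites $u$ with $\tau'(F_\sigma(u))\ne t$. Put $\psi_{j,\sigma}=0$ if $(j,\sigma)$ is not in the catalogue.

\begin{lemma}\label{lem:density}
Let $u$ be a $\sigma$-typical site with $\tau'(F_\sigma(u))<\infty$. Then for every group $g$,
\[
  \frac{(1-\eta)^T}R\le\sum_{j\text{ in group }g}\psi_{j,\sigma}(u)\le\frac{(1+\eta)^T}R .
\]
\end{lemma}

\begin{proof}
Let $t=\tau'(F_\sigma(u))$, and choose $j$ uniformly from group $g$. The sum equals
\[
  \frac1R\,\E_j\Bigl[v_t(A_\sigma(j))\cdot\one\{\tau(A_\sigma(j))=t\}\cdot\frac{d\mu_{j,\sigma}}{d\nu}(u)\Bigr].
\]
Condition on a record $A_\sigma(j)$ with $\tau=t$, and on the digits $\chi_{\sigma^{t'}}(y_{t'})$ for all $t'$. The tags $y_1,\dots,y_T$ are then independent of each other and of $F$, and each is uniform among the tags with its digit.
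The density of the resulting site at $u$ is a product. The record $F$ contributes the factor $1/\Pr[\tau'=t]$. Each of the $T$ tags contributes a factor in $[1-\eta,1+\eta]$, by Lemma~\ref{lem:insert}(b). The remaining seeds contribute the factor $1$.
Since $A_\sigma(j)$ is a uniform record, the claim follows from Lemma~\ref{lem:schedule}(i).
\end{proof}

\paragraph{Points.}
Define $p_{j,\sigma}(u)=(1+\eta)^{-T}\psi_{j,\sigma}(u)$ if $u$ is $\sigma$-typical, and $p_{j,\sigma}(u)=0$ otherwise.
By Lemma~\ref{lem:density}, these numbers sum to at most $1/R$ over each group, and hence to at most $1$ over all parts.

A \emph{random point} is obtained by drawing a site $u$ from $\nu$ and then, independently for each label $\sigma$, drawing an \emph{owner}. The owner is part $j$ with probability $p_{j,\sigma}(u)$, and there is no owner with the remaining probability.
The set $(j,\sigma)$ covers the point if $j$ is its owner for $\sigma$.
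Let $\bar f(S)$ be the probability that a random point is covered by some set in $S$. Then
\begin{equation}\label{eq:fbar}
  \bar f(S)=\int\Bigl(1-\prod_\sigma\Bigl(1-\sum_{j:\,(j,\sigma)\in S}p_{j,\sigma}(u)\Bigr)\Bigr)\,d\nu(u).
\end{equation}

\subsection{Correctness of the Function Values}

Fix a label $\kappa$. We first bound the red sets from below.

\begin{lemma}\label{lem:red}
The family $S$ of red sets satisfies $\bar f(S)\ge1-3\eps$.
\end{lemma}

\begin{proof}
The $\kappa$-typical sites with $\tau'(F_\kappa(u))<\infty$ have measure at least $1-\eps-T\eta\ge1-2\eps$.
By Lemma~\ref{lem:density}, at each of them we have $\sum_jp_{j,\kappa}(u)\ge\bigl(\frac{1-\eta}{1+\eta}\bigr)^T\ge1-\eps$.
\end{proof}

To bound the blue sets, we give each site its price under the true label, $q_\kappa(u)=q(F_\kappa(u))$.

\begin{lemma}\label{lem:oneblue}
Every blue set $(j,\sigma)$ satisfies
\[
  \int q_\kappa(u)\,p_{j,\sigma}(u)\,d\nu(u)\le\frac{\lambda(A_\kappa(j))+\eps}{K_0}.
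\]
\end{lemma}

\begin{proof}
Let $t$ be the date of $(j,\sigma)$, and let $A=A_\kappa(j)$. The phase of the set lies in $\{(t-1)R+1,\dots,tR\}$. Hence $\sigma^{t'}=\kappa^{t'}$ for $t'<t$, and $\sigma^{t'}$ is far from $\kappa^{t'}$ for $t'\ge t$.
In particular, $v_t(A_\sigma(j))=v_t(A)$.

Draw $u$ from $\mu_{j,\sigma}$, and let $F$ be the record drawn in Step~1. The record $F_\kappa(u)$ has the same delay as $F$ and the same entries before date $t$.
Its seeds at dates $t'\ge t$ are fresh, because $\kappa^{t'}\ne\sigma^{t'}$.
By Lemma~\ref{lem:insert}(a), except with probability $T\eta$, its digit at every date $t'\ge t$ equals $\chi_{\kappa^{t'}}(y_{t'})$.
These values are the digits of $A$ for $t\le t'<t+L$. For later dates they are uniform and independent of each other and of $F$.
Thus $F_\kappa(u)$ can be coupled with the spliced record $F^{A,t}$ so that the two differ with probability at most $T\eta$.

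Since $p_{j,\sigma}\le\psi_{j,\sigma}$, Lemma~\ref{lem:schedule}(ii) gives
\[
  \int q_\kappa\,p_{j,\sigma}\,d\nu\le\frac{v_t(A)}{K_0}\bigl(\E[q(F^{A,t})]+T\eta\bigr)\le\frac{\lambda(A)+\eps}{K_0}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:blue}
Every independent family $S$ of blue sets satisfies $\bar f(S)\le\rs+5\eps$.
\end{lemma}

\begin{proof}
The phase of a blue set with label $\sigma$ is the first index at which $\sigma$ differs from $\kappa$. So all sets of $S$ with the same label have the same phase, and their parts lie in one group.
Each inner sum in~\eqref{eq:fbar} is therefore at most $1/R$.

For $0\le x\le1/R$ we have $1-x\ge e^{-xR/(R-1)}\ge e^{-(1+\eps)x}$. Put $\Lambda(u)=\sum_{(j,\sigma)\in S}p_{j,\sigma}(u)$. By concavity and~\eqref{eq:tangent}, the integrand in~\eqref{eq:fbar} is at most
\[
  1-e^{-(1+\eps)\Lambda(u)}\le(1+\eps)\bigl(1-e^{-\Lambda(u)}\bigr)\le(1+\eps)\bigl(\Phi(q_\kappa(u))+q_\kappa(u)\Lambda(u)\bigr).
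\]
We integrate and apply Lemma~\ref{lem:oneblue}, using that $S$ has at most one set in each part. This gives
\[
  \bar f(S)\le(1+\eps)\Bigl(\int\Phi(q_\kappa)\,d\nu+\frac1{K_0}\sum_{j\in\cJ}\lambda(A_\kappa(j))+\eps\Bigr)
  =(1+\eps)\bigl(\E[\Phi(q)]+\E[\lambda]+\eps\bigr).
\]
The equality holds because a uniform site and a uniform part have uniform records under $\kappa$.
By Lemma~\ref{lem:schedule}(iii), the right-hand side is at most $(1+\eps)(\rs+2\eps)\le\rs+5\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hard}]
Each part has at most one set for each of the $B^{\ell H}$ labels. So there are at most $(1+B^{\ell H})^{K_0}=e^{O(\ell K_0)}$ independent families.
Draw $O(\ell K_0/\eps^2)$ independent random points, and let $f(S)$ be the fraction of them covered by $S$.
By Hoeffding's inequality and a union bound, some outcome satisfies $|f(S)-\bar f(S)|\le\eps$ for all independent $S$. Fix such an outcome.
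By Lemmas~\ref{lem:red} and~\ref{lem:blue}, for every label $\kappa$ the red sets have value at least $1-4\eps$, and every independent family of blue sets has value at most $\rs+6\eps$.
Replacing $\eps$ by $\eps/6$ proves the lemma, with $c_0=DT$.
\end{proof}

\end{document}
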